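\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\begin{center}
{\bf\Large THE RICCI CURVATURE OF THE K\"AHLER-RICCI FLOW\\[4pt]
ON VARIETIES WITH LOG TERMINAL SINGULARITIES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
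\end{center}

\bigskip
\noindent{\bf Abstract} \ We prove that the weak K\"ahler-Ricci flow on a compact K\"ahler space with log terminal singularities has bounded Ricci curvature at all positive times before it becomes singular. The lower bound was conjectured by Song and Tian. It follows that each time slice is a noncollapsed RCD space homeomorphic to the variety, also after divisorial contractions and flips. The main tool is a pointwise estimate for the complex Hessian of solutions of the Poisson equation on singular K\"ahler spaces.

\bigskip
{\footnotesize \tableofcontents}

\section{Introduction}

The K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial\omega}{\partial t}=-\Ric(\omega)
\end{equation}
is expected to carry out the Minimal Model Program by analytic means. Contractions and flips produce singular varieties, so the flow has to be understood on such varieties. Song and Tian \cite[Theorem A.1]{ST} constructed a unique weak solution on every $\mathbf{Q}$-factorial projective variety $X$ with log terminal singularities. The initial current lies in an ample class $H$, and has bounded potentials and an $L^p$ volume density for some $p>1$. The solution exists until $T_0=\sup\{t~|~H+tK_X\text{ is nef}\}$, is smooth on $X_{reg}$, and has volume form comparable to a smooth one for $t>0$. Existence and uniqueness were later extended to K\"ahler spaces, to rougher initial data and to log canonical singularities (\cite{GZ2}, \cite{EGZ2}, \cite{GLZ}, \cite{CGLS}).

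Much less is known about the geometry of these solutions near $X_{sing}$. Song and Tian bounded the scalar curvature when $X$ has a crepant resolution \cite[Corollary A.3]{ST}, and showed that the flow is smooth on orbifolds. In general they conjectured \cite[Section 6.2]{ST} that for $t\in(0,T_0)$ the Ricci curvature of $\omega(t)$ is bounded from below, and that the metric completion of $X_{reg}$ is homeomorphic to $X$. Diameter and Sobolev estimates were obtained by Guo, Phong, Song and Sturm \cite{GPSS}. Following work of Sz\'ekelyhidi \cite{Sz} and others, Guo, Song and Sturm \cite{GSS} proved that a singular K\"ahler metric with a Ricci lower bound defines an RCD space homeomorphic to $X$. This covers K\"ahler-Einstein metrics, but along the flow the lower bound is what has to be proved. The recent results of \cite{JS}, \cite{LZ} and \cite{LTZ} on finite and infinite time limits concern flows on smooth manifolds.

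Our main theorem proves the conjectured lower bound, together with an upper bound.

\bigskip
\noindent{\bf Theorem A.1~} {\it Let $X$ be a compact normal K\"ahler space with log terminal singularities and let $\omega(t)$, $t\in(0,T_0)$, be a weak K\"ahler-Ricci flow on $X$. Then for any $0<T_1<T_2<T_0$ there exists $C>0$ such that on $[T_1,T_2]\times X_{reg}$,
\begin{equation}
-C\omega\leq \Ric(\omega)\leq C\omega .
\end{equation}
In particular, this holds for every solution given by \cite[Theorem A.1]{ST}.}
\bigskip

Weak flows are defined in Definition \ref{weak}. Nothing is assumed about the dimension or the resolutions of $X$, and $X$ need not be projective or $\mathbf{Q}$-factorial. The Ricci tensor cannot be replaced by the full curvature tensor: the Ricci-flat metrics on nodal threefolds studied in \cite{HS} are static solutions with non-flat tangent cones.

\bigskip
\noindent{\bf Corollary A.2~} {\it Under the assumptions of Theorem A.1, the following hold.
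\begin{enumerate}
\item For each $t\in(0,T_0)$, the metric completion of $(X_{reg},\omega(t))$ is a noncollapsed RCD space homeomorphic to $X$.
\item The metrics $\omega(t)$, $t\in[T_1,T_2]$, are uniformly equivalent and dominate a K\"ahler form on $X$.
\item The scalar curvature is bounded and Lipschitz with respect to $\omega(t)$, uniformly for $t\in[T_1,T_2]$.
\end{enumerate}}

\noindent{\bf Corollary A.3~} {\it Suppose that the flow is continued through a divisorial contraction or a flip as in \cite[Theorem B.1]{ST}. Then the conclusions of Theorem A.1 and Corollary A.2 hold on the new variety, between the time of the surgery and the next singular time.}
\bigskip

Locally $\Ric(\omega)$ is the complex Hessian of a solution of the heat equation, and Theorem A.1 rests on the following linear estimate. Admissible metrics are defined in Definition \ref{adm}, and $[\,\cdot\,]_\alpha$ is the H\"older seminorm for the distance of $\omega$.

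\bigskip
\noindent{\bf Theorem B.1~} {\it Let $\omega$ be an admissible metric on $X^n$ with $\Ric(\omega)\geq-\omega$. Let $x\in X_{reg}$, and suppose that the ball $B=B(x,1)$ has volume at least $\kappa$ and lies in a Stein open set $U$ such that
\begin{enumerate}
\item $\omega=\ddbar\phi_U$ on $U$, with $|\phi_U|\leq M$ for some $M\geq1$;
\item $mK_X$ has a generator $\sigma$ on $U$, and $F=\log(\omega^n/|\sigma|^{2/m})$ satisfies $[F]_{\alpha,B}\leq1$ for some $\alpha\in(0,1]$.
\end{enumerate}
Then for any $\delta_0>0$ there exists $C=C(n,m,\kappa,\alpha,\delta_0)$ such that every bounded $u\in C^\infty(B\cap X_{reg})$ satisfies
\begin{equation}
|\ddbar u|_\omega(x)\leq CM^{\delta_0}\left(\|u\|_{L^\infty(B)}+[\Delta u]_{\alpha,B}\right).
\end{equation}}

The closest earlier results are those of Hein-Sun \cite{HS}, Chiu \cite{Ch} and Chiu-Sz\'ekelyhidi \cite{CS}. On a Calabi-Yau cone, harmonic functions of degree less than two are pluriharmonic (\cite{CH}, \cite{HS}, \cite{Ch}), but those of degree two need not be. So if the ball of radius $e^{-s}$ is conical up to an error $\eta_s$, the complex Hessian may grow by a factor $1+O(\eta_s)$ at that scale. Volume comparison only bounds $\sum\eta_s^2$. We close this gap in two steps. First we bound $\sum\eta_s^p$ for every $p>1$, by an inequality of \L ojasiewicz type for the volume ratio. Such an inequality was used by Colding and Minicozzi \cite{CM} for cones with smooth cross section. Ours allows singular cross sections, and builds on the work of Donaldson-Sun \cite{DS} and on the volume minimization principle of \cite{MSY}. Second, we show that the true loss at each scale is the distance from the squared distance function to the K\"ahler potentials, and that this smaller quantity is summable.

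The constants come from compactness arguments. We obtain no rate for the constant of Theorem A.1 as $T_1\to0$ or $T_2\to T_0$.

The paper is organized as follows. Section \ref{s2} collects the results that we quote. In Section \ref{s3} we prove the summability of $\eta_s^p$, and in Section \ref{s4} we prove Theorem B.1. In Section \ref{s5} we approximate the flow by a delayed equation with a built-in Ricci lower bound, and prove Theorem A.1 and its corollaries.

\section{Preliminaries}\label{s2}

\subsection{Singular K\"ahler metrics}

Let $X$ be a compact connected normal K\"ahler space with log terminal singularities, of dimension $n\geq2$ (normal curves are smooth). Smooth functions and forms on $X$ are local restrictions of smooth ambient ones, and closed $(1,1)$-forms are assumed to have local potentials. Fix a K\"ahler form $\theta$. A smooth volume form $\Omega$ is locally a smooth positive multiple of the measure $|\sigma|^{2/m}$, where $\sigma$ generates $mK_X$. We write $\chi=\ddbar\log\Omega$.

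\begin{definition}\label{weak}
A weak K\"ahler-Ricci flow is a family $\omega(t)=\theta_0+t\chi+\ddbar\varphi$, $t\in(0,T_0)$, of positive currents in K\"ahler classes, where $\theta_0$ is a smooth closed form, $\varphi$ is a smooth solution of
$$\dot\varphi=\log\frac{(\theta_0+t\chi+\ddbar\varphi)^n}{\Omega}\quad\text{on }(0,T_0)\times X_{reg},$$
and $\varphi$, $\dot\varphi$ are bounded on $[T_1,T_2]\times X_{reg}$ whenever $0<T_1<T_2<T_0$.
\end{definition}

The solutions of \cite{ST} are of this kind, since their volume estimate bounds $\dot\varphi$.

\begin{definition}\label{adm}
A positive current $\omega$ in a K\"ahler class is an admissible metric if it has bounded local potentials, it is a smooth K\"ahler metric on $X_{reg}$, $\log(\omega^n/\Omega)$ is bounded, and $\Ric(\omega)\geq-\lambda\omega$ on $X_{reg}$ for some $\lambda\geq0$.
\end{definition}

We put $\Delta=\tr_\omega\ddbar$, $dd^c=\frac1{2\pi}\ddbar$ and $dV=(\omega/2\pi)^n$, and write $|E|$ for the volume of a set $E$. The Riemannian metric $g$ is normalized so that $\ddbar|z|^2$ gives the Euclidean distance. The Euclidean unit ball then has volume one, and $|\nabla u|^2=4|\partial u|^2$ for real $u$.

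\begin{theorem}[{\cite[Theorem 1.1, Corollary 1.1, Section 2]{GSS}}]\label{rcd}
If $\omega$ is admissible, the completion of $(X_{reg},\omega)$ is a compact noncollapsed RCD space with the same Ricci lower bound, and the identity of $X_{reg}$ extends to a homeomorphism onto $X$. There are cutoff functions in $C_c^\infty(X_{reg})$ which exhaust $X_{reg}$ and whose gradients tend to zero in $L^2$.
\end{theorem}

All tensor calculations are made on $X_{reg}$. The cutoff functions show that the divergence theorem holds for $L^2$ vector fields with $L^1$ divergence, and that a bounded function with $\Delta u\geq-C$ on $X_{reg}$ is a $W^{1,2}_{loc}$ subsolution across $X_{sing}$. We use the following standard facts on noncollapsed RCD spaces freely.
\begin{enumerate}
\item Volume and Laplacian comparison, De Giorgi-Moser theory and the Bakry-\'Emery estimate hold, and there are cutoff functions with bounded gradient and Laplacian (\cite{AGS}, \cite{Gi}, \cite{MN}).
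\item If $\lambda r^2\leq1$, then $\sup_{B_{r/2}}|\nabla u|\leq C\sup_{B_r}(r^{-1}|u|+r|\Delta u|)$ (\cite{Ji}). Applied to holomorphic functions, this shows that an admissible metric dominates a multiple of $\theta$.
\item Sequences with uniform Ricci and volume lower bounds subconverge, volumes converge, and a limit which is a volume cone is a metric cone (\cite{DG}).
\item Bounded sequences of harmonic functions subconverge, locally uniformly and strongly in $W^{1,2}_{loc}$, to harmonic functions. Every harmonic function on a limit ball is such a limit on each smaller ball (\cite{AH}).
\end{enumerate}

\begin{theorem}[{\cite[Theorem 3.1]{GPSS}}]\label{sob}
Let $\omega$ be admissible, with class in a fixed compact segment of K\"ahler classes and $|\log(\omega^n/\Omega)|\leq A$. There are $q>1$ and $C$, independent of $\omega$ and of its Ricci lower bound, such that $\|u\|_{L^{2q}}\leq C\|u\|_{W^{1,2}}$. In particular, balls of a fixed radius have uniformly positive volume.
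\end{theorem}

The cited theorem applies directly when $\log(\omega^n/\Omega)$ is smooth. In general, approximate this function by uniformly bounded smooth ones. The potentials converge uniformly \cite{GZ1}, so both sides of the inequality converge for each $u\in C_c^\infty(X_{reg})$.

\subsection{$L^2$ estimates and pluripotential theory}

Let $D\subset X$ be a Stein open set and $\omega$ an admissible metric. The next two theorems are known on Stein manifolds. They hold on $D$ because we may remove a hypersurface containing $D\cap X_{sing}$, across which $L^2$ holomorphic functions extend.

\begin{theorem}[H\"ormander, see {\cite[Chapter VIII]{De}}]\label{hor}
Let $\omega=\ddbar\phi$ on $D$, $\Ric(\omega)\geq-\lambda\omega$ and $k>\lambda$. If $u\in L^2(D,e^{-k\phi}dV)$ is orthogonal to the holomorphic functions, then
$$(k-\lambda)\int_D|u|^2e^{-k\phi}dV\leq\int_D|\dbar u|^2e^{-k\phi}dV.$$
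\end{theorem}

\begin{theorem}[Berndtsson, see \cite{BL}, \cite{GuZh}]\label{convex}
Let $\sigma$ generate $mK_X$ on $D$. Let $G$ be bounded and plurisubharmonic on $D$, with $G\leq-L$ on a nonempty open set $P\subset\subset D$. Let $\|\ell\|_t$ be the norm of the functional $\ell(f)=\int_Pf|\sigma|^{2/m}\big/\int_P|\sigma|^{2/m}$ on the holomorphic functions in $L^2(\{G<-t\},|\sigma|^{2/m})$. Then $\log\|\ell\|_t$ is convex for $t<L$.
\end{theorem}

We also use Bedford-Taylor theory on complex spaces \cite{Be}. For bounded plurisubharmonic functions $u,v$ with zero boundary values and finite Monge-Amp\`ere mass, integration by parts is allowed, and Cegrell's inequality \cite[Section 5]{Ce} reads
\begin{equation}\label{ceg}
\int_Ddd^cu\wedge(dd^cv)^{n-1}\leq\Big(\int_D(dd^cu)^n\Big)^{1/n}\Big(\int_D(dd^cv)^n\Big)^{1-1/n}.
\end{equation}
Its proof consists of integration by parts and the Cauchy-Schwarz inequality, and is the same on a normal space.

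\section{Volume ratios and limit cones}\label{s3}

In Sections \ref{s3} and \ref{s4} we assume the hypotheses of Theorem B.1, except that $x$ may be singular until Section \ref{s42}. Unless stated otherwise, constants depend only on $n,m,\kappa,\alpha,\delta_0$. After a fixed rescaling, we may assume that the hypotheses hold on $B(x,100)$ and that $X\neq B(x,100)$.

\subsection{K\"ahler potentials at almost conical scales}

Fix a base point $p\in B(x,1)$. For integers $l\geq-3$, let $V_l$ be the volume of $B(p,e^{-l})$ divided by that of the ball of the same radius in the comparison space form. Then $V_l$ is increasing and $c\leq V_l\leq1$. For $s\geq0$ put
$$\eta_s^2=e^{-\alpha s}+\sum_{l\geq-3}e^{-\alpha|s-l|}(V_{l+1}-V_l).$$
Then
\begin{equation}\label{eta}
\sum_s\eta_s^2\leq C,\qquad e^{-1/2}\leq\eta_{s+1}/\eta_s\leq e^{1/2}.
\end{equation}
In particular, $\eta_s$ exceeds a given threshold for only a bounded number of $s$.

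To work {\it at scale $s$} means to multiply $\omega$, $\phi_U$ and all other potentials by $e^{2s}$. We then write $\eta=\eta_s$, $B_r=B(p,r)$ and $\rho=d_\omega(p,\cdot)^2$, and we multiply $\sigma$ by a constant so that $F(p)=0$. Thus $\Ric\geq-\lambda\omega$ with $\lambda\leq\eta^2$, and $|F|\leq C\eta^2$ on $B_{20}$. By a {\it potential} we always mean a function $\phi_U+\re f$ with $f$ holomorphic.

The first lemma is a version of an estimate of Cheeger and Colding \cite{CC}.

\begin{lemma}\label{poisson}
At scale $s$ there is a function $b=b_s$ with $\Delta b=n$ and $|b|+|\nabla b|\leq C$ on $B_6$ such that
$$\int_{B_4}\left(|b-\rho|+|\nabla(b-\rho)|+|\nabla^2b-2g|^2+|\Ric|+|\nabla F|^2\right)dV\leq C\eta^2.$$
In particular, $|b-\rho|\leq C\eta^{2/(2n+1)}$ on $B_4$.
\end{lemma}

\begin{proof}
We have $|\partial\rho|^2=\rho$ and $\Delta\rho\leq n+C\lambda$. Let $\zeta$ equal $1$ on $[0,64]$ and vanish on $[100,\infty)$. Then $\int\zeta(\rho)(n-\Delta\rho)=\int(n\zeta+\rho\zeta')dV$. This integral depends only on the volumes of the balls of radius between $8$ and $10$, and vanishes if their volume ratio is constant. So the measure $n-\Delta\rho$ has total variation at most $C\eta^2$ on $B_8$.

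Solve $\Delta b=n$ with $b-\rho\in W_0^{1,2}(B_8)$. If a function $f$ and a vector field $Y$ are bounded by $1$, the solution $h\in W_0^{1,2}(B_8)$ of $\Delta h=f+\mathrm{div}\,Y$ is uniformly bounded. Pairing $h$ with $\Delta(b-\rho)$ bounds the first two terms, on all of $B_8$. Hence $|\partial b|^2-b=O(\eta^2)$ in $L^1(B_6)$. The third term is bounded by integrating
$$\Delta(|\partial b|^2-b)=|\nabla^{2,0}b|^2+|\ddbar b-\omega|^2+\Ric(\partial b,\dbar b)$$
against a cutoff function. The form $\Ric+\lambda\omega\geq0$ has trace $n\lambda-\Delta F$, so the last two terms are bounded by integrating $\Delta F$ and $\Delta F^2$ against cutoff functions.
\end{proof}

For a real harmonic function $\Psi$, let $a(\Psi,r)=\inf_h\|\dbar(\Psi+\sqrt{-1}h)\|_{L^2(B_r)}$, where $h$ runs over the real functions in $W^{1,2}(B_r)$.

\begin{lemma}\label{gauge}
For every $\delta>0$ there is $C_\delta$ such that if $\eta\leq C_\delta^{-1}$, then
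$$a(\Psi,4/e)\leq\delta\,a(\Psi,4)+C_\delta\|\ddbar\Psi\|_{L^2(B_4)}.$$
\end{lemma}

\begin{proof}
Up to a constant factor, $a(\Psi,r)$ is the distance from the coclosed form $Jd\Psi$ to the exact forms. If the lemma fails, we obtain spaces with $\eta_j\to0$, converging to a cone with vertex $o$, and coclosed forms $\vartheta_j=Jd\Psi_j-dh_j$ with $\|\vartheta_j\|_{L^2(B_4)}=1$ and $\|d\vartheta_j\|_{L^2(B_4)}\to0$, which stay away from the exact forms on $B_{4/e}$. The functions $h_j$ are harmonic, so $\vartheta_j$ is locally bounded and Hodge harmonic. By the Bochner formula it is uniformly bounded in $L^\infty\cap W^{1,2}(B_3)$.

Let $f_j=\frac12\langle\vartheta_j,db_j\rangle$. Since $\vartheta_j$ is coclosed,
$$|\Delta f_j|\leq C\left(|\nabla\vartheta_j||\nabla^2b_j-2g|+|\Ric|\right)\to0\quad\text{in }L^1(B_3).$$
So $f_j$ subconverges in $L^2$ to a harmonic function $f$. Also $\int\zeta'(b_j)f_j\,dV=0$ for cutoff functions $\zeta$, which gives $f(o)=0$. Hence $f=r\partial_rh'$ for a harmonic function $h'$. Let $h_j'\to h'$ be harmonic on $B_2$, and put $\vartheta_j'=\vartheta_j-dh_j'$. Then $\langle\vartheta_j',db_j\rangle\to0$ in $L^2$.

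The divergence of $\vartheta_j'\otimes\vartheta_j'-\frac12|\vartheta_j'|^2g$ is bounded by $C|\vartheta_j'||d\vartheta_j|$. Pairing it with $\zeta(b_j)\nabla b_j$ gives
$$\int\left((n-1)\zeta(\rho)+\rho\zeta'(\rho)\right)|\vartheta_j'|^2dV\to0.$$
So any limit of the measures $\rho_*(|\vartheta_j'|^2dV)$ equals $c\rho^{n-2}d\rho$ on $(0,4)$. Since $\vartheta_j'$ is uniformly bounded, $c=0$. Thus $\vartheta_j'\to0$ in $L^2(B_{4/e})$, a contradiction.
\end{proof}

Let $a_s=a(b_s-\phi_U,4)$ at scale $s$. Then $a_0\leq CM$ and $a_{s+1}\leq Ca_s+C\eta_s$. For any $\delta>0$, the two lemmas give $a_{s+1}\leq\delta a_s+C_\delta\eta_s$ for all but a bounded number of $s$. By (\ref{eta}),
$$a_s\leq C_\delta(\delta^sa_0+\eta_s)\qquad\text{for }\delta\leq e^{-1}.$$
Taking $\delta$ small, we find $s_*$ with $e^{2s_*}\leq CM^{\delta_0}$ and $a_{s_*}\leq C$ at every base point. {\it From now on we replace $\omega$ by $e^{2s_*}\omega$}, and define $\eta_s$ and $a_s$ for the new metric. Then $a_0\leq C$, and the same estimate gives
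\begin{equation}\label{as}
a_s\leq C\eta_s\qquad\text{for all }s\geq0,\ p\in B(x,1).
\end{equation}
The constant $M$ plays no further role.

The next proposition uses peak sections, as in \cite{DS} and \cite{LS}.

\begin{proposition}\label{pot}
There are $\eta_{\circ},r_0>0$ with the following properties.
\begin{enumerate}
\item If $\eta_s\leq\eta_{\circ}$, then at scale $s$ there is a potential $\phi$ with $|\phi-b|+|\nabla(\phi-b)|\leq C\eta$ on $B_3$ and $\|\nabla^2\phi-2g\|_{L^2(B_3)}\leq C\eta$.
\item If $0<r=d_\omega(x,y)\leq r_0$, there is a holomorphic function $f$ on $B(x,4r)$ with $|f|\leq C$, $f(x)=0$ and $|f(y)|\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a large $\Lambda$. If $\eta$ is small, (\ref{as}) at a larger scale gives a harmonic function $G$ on $B_\Lambda$ such that $|\dbar G|$ and $|\re G+\phi_U-\rho|$ are uniformly small. Let $\zeta$ be a cutoff function on $B_\Lambda$, equal to $1$ on $B_{\Lambda/2}$. Theorem \ref{hor} gives a holomorphic function $f$ on $U$ for which
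$$\int_U|f-\zeta e^{-G/2}|^2e^{-\phi_U}dV$$
is as small as we please, if $\Lambda$ is large and then $\eta$ is small. The function $q=fe^{G/2}$ satisfies $\dbar q=\frac12q\,\dbar G$. Hence $|\Delta q|\leq C|\nabla q|$ and $\Delta|q-1|^2\geq-C|q-1|^2$, so $q$ is uniformly close to $1$ on $B_4$. Therefore $\phi'=\phi_U-\log|f|^2$ is a potential, uniformly close to $\rho$ on $B_4$.

The set $\{\phi'<15\}\subset\subset B_4$ is Stein. On it, Theorem \ref{hor} and (\ref{as}) show that $b_s-\phi_U$ is within $C\eta$ in $L^2$ of the real part of a holomorphic function. The difference is harmonic, so the gradient estimate and the Bochner formula give the first statement.

For the second, note that
\begin{equation}\label{mv}
\Delta(|f|^2e^{-\phi_U})\geq-n|f|^2e^{-\phi_U}.
\end{equation}
So $|f|^2e^{-\phi_U}$ is bounded, is close to $1$ at $p$, and is at most $1/4$ at distance more than some fixed $C_1$ from $p$, in the region where the hypotheses hold. Rescale so that $r=1$. By (\ref{eta}) and the first statement at a boundedly larger scale, there is a potential $\phi$ with $|\phi|\leq C$ on $B(x,5)$. Suppose $\phi(y)\geq\phi(x)$; otherwise exchange the roles of $x$ and $y$. By (\ref{eta}), the construction above can be made at $p=y$ for the metric $k\omega$, with $C_1^2<k\leq C$. After multiplying $f$ by an exponential factor, we get a bounded holomorphic function $f_1$ on $B(x,4)$ with $|f_1(y)|\geq\frac34e^{k\phi(y)/2}$ and $|f_1(x)|\leq\frac12e^{k\phi(x)/2}$. A multiple of $f_1-f_1(x)$ has the required properties.
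\end{proof}

The following consequence will be used in Section \ref{s5}. See \cite{GSS} for related H\"older estimates.

\begin{lemma}\label{holder}
Let $\omega$ and $\omega'$ be admissible. Suppose that $\log(\omega^n/\Omega)$ is smooth on $X$, $\Ric(\omega')\geq-A\omega'$ and $\theta\leq A\omega'$. Then $d_\omega\leq Cd_{\omega'}^{\,\beta}$, where $C,\beta>0$ depend only on $X$, $\theta$, $\omega$ and $A$.
\end{lemma}

\begin{proof}
After a fixed rescaling, Proposition \ref{pot} applies to $\omega$ at every point. Suppose $B_{\omega'}(x,r')\subset B_\omega(x,4r)$ with $r\leq r_0$ and $r'\leq1$. Apply the gradient estimate for $\omega'$ to the functions of Proposition \ref{pot}(2). It shows that $B_{\omega'}(x,cr')$ contains no point $y$ with $d_\omega(x,y)=r$. By connectedness, $B_{\omega'}(x,cr')\subset B_\omega(x,r)$. Now iterate. The iteration starts at a uniform radius because $\theta\leq A\omega'$ and $d_\omega$ induces the topology of $X$.
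\end{proof}

From now on $p=x$. We also need potentials on large balls. When $\eta_s\leq\eta_{\circ}$, define at scale $s$
$$y_s=\inf\Big\{\sup_{B_1}|b_s-\phi|~\Big|~\phi\text{ is a potential on }B_1\Big\}\leq C\eta_s.$$
Let $\varepsilon>0$ be small and let $\eta=\eta_s$ be small in terms of $\varepsilon$. We write $A\lesssim A'$ if $A\leq\eta^{-c_n\varepsilon}A'$, where $c_n$ depends only on $n$ and may change from line to line. Put
$$R=\eta^{-\varepsilon},\qquad s'=s-1-\lceil\tfrac12\log R\rceil.$$
Take $b=b_{s'}$ and a potential $\phi$ which attains $y_{s'}$ up to $\eta^2$, and view them at scale $s$. They are defined on $B_{e\sqrt R}$, and are uniformly close to $\rho$ there. Put
\begin{equation}\label{large}
D_R=\{\phi<R\}\subset\subset B_{2\sqrt R},\qquad\nu=e^{-\phi}dV,\qquad\Psi=b-\phi,\qquad w=|\partial\phi|^2-\phi.
\end{equation}
The set $D_R$ is Stein. Let $\Pi$ be the projection of $L^2(D_R,\nu)$ onto the holomorphic functions. The function $\Psi$ is harmonic and $\Delta w\geq-\lambda|\partial\phi|^2$. So Lemma \ref{poisson}, the gradient estimate and the mean value inequality give
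\begin{equation}\label{largeest}
\sup_{D_R}\left(|\Psi|+|\nabla\Psi|+w^+\right)\lesssim y_{s'}+\eta^2\lesssim\eta,\qquad
\|w\|_{L^2(D_R,dV)}+\|\nabla^{2,0}\phi\|_{L^2(D_R,dV)}\lesssim\eta.
\end{equation}
The same estimates on balls of radius $R^{-1/2}$ give, for harmonic $v$,
\begin{equation}\label{sup}
\sup_{\{\phi\leq R/2\}}(|v|+|\nabla v|)e^{-\phi/2}\lesssim\|v\|_{L^2(D_R,\nu)}.
\end{equation}
Note that $e^{-c\sqrt R}$ is smaller than any fixed power of $\eta$.

\subsection{Holomorphic functions on limit cones}

Consider a sequence $(X_j,\omega_j,x_j)$ of spaces as above, viewed at scales $s_j$ with $\eta_j:=\eta_{s_j}\to0$. A subsequence converges to a metric cone $(\cC,o)$, which we call a {\it limit cone}. We write $V_j$ for $V_{s_j}$ and $V(\cC)=\lim V_j$, and we pass to subsequences freely.

A function on $B_r\subset\cC$ is {\it holomorphic} if on each smaller ball it is a uniform limit of holomorphic functions on $X_j$, called {\it lifts}. Let $\cR_d$ be the space of functions which are homogeneous of degree $d$ and holomorphic on every ball, and let $\cR=\bigoplus_d\cR_d$. Nonzero degrees are at least $1$, by the gradient estimate.

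For harmonic $f,h$ on $B_r\subset\cC$, choose harmonic approximations $f_j,h_j$ and put
$$\mathcal{B}_\zeta(f,h)=\lim_j\int\zeta(\rho)\langle\dbar f_j,\dbar h_j\rangle dV,\qquad\zeta\in C_c^\infty([0,r^2)).$$
We may assume that all these limits exist. They do not depend on the approximations. By Theorem \ref{hor} on sublevel sets of potentials, $f$ is holomorphic if and only if $\mathcal{B}_\zeta(f,f)=0$ for all $\zeta$. In particular, further subsequences do not change $\cR$.

The following lemma adapts results of \cite{DS} to our setting.

\begin{lemma}\label{ring}
\begin{enumerate}
\item The homogeneous components of a holomorphic function on $B_r$ belong to $\cR$.
\item $\cR$ is a domain and $\sum_{d\leq q}\dim\cR_d\leq C(1+q)^n$.
\item There is $q_0$, independent of $\cC$, such that the spaces $\cR_d$ with $0<d\leq q_0$ have no common zero other than $o$.
\item $\cR$ is finitely generated.
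\end{enumerate}
\end{lemma}

\begin{proof}
1. We have $\int\zeta(b_j)\langle\dbar f_j,\dbar h_j\rangle=-\int\zeta'(b_j)\langle\dbar f_j,\dbar b_j\rangle\overline{h_j}$. As in Lemma \ref{gauge}, the Laplacian of $\langle\dbar f_j,\dbar b_j\rangle$ tends to zero in $L^1_{loc}$, so its limit is harmonic. If $h$ is homogeneous of degree $d$, it follows that $\mathcal{B}_\zeta(f,h)=c(f,h)\int\zeta'(\rho)\rho^d\,dV$ for all $\zeta$. Since $\mathcal{B}_\zeta$ is Hermitian, different degrees are $\mathcal{B}_\zeta$-orthogonal. So $c(f_d,f_d)=0$ for each component $f_d$ of a holomorphic function $f$.

2. Let $f\neq0$ have lifts $f_j$. The functions $\log|f_j|$ are subharmonic, so $f\neq0$ almost everywhere by the weak Harnack inequality. Hence $\cR$ is a domain. Take a homogeneous basis $\{f_i\}$ of $\bigoplus_{d\leq q}\cR_d$, orthonormal for $e^{-\rho}dV$. By (\ref{mv}) and the mean value inequality, $\sum|f_i|^2e^{-\rho}\leq C$ on $\cC$. Since $\int\rho|f_i|^2e^{-\rho}dV=n+\deg f_i$, each $f_i$ has half of its mass in $\{\rho\leq2(n+q)\}$. This gives the bound.

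3. Let $y\neq o$. Proposition \ref{pot}(2) gives in the limit a holomorphic $f$ with $f(o)=0$ and $|f(y)|\geq1$, whose components satisfy $|f_d(y)|\leq C2^{-d}$. Now use part 2.

4. Let $z=(z_1,\dots,z_N)$ be homogeneous of positive degrees, with no common zero other than $o$. By part 2, the Zariski closure $Z$ of $z(\cC)$ is irreducible of dimension at most $n$. Over any fixed ball in $\mathbf{C}^N$, lifts of $z$ are proper, hence finite. Their images are analytic of pure dimension $n$ and have bounded volume. By Bishop's theorem \cite{Bi}, $z(\cC)$ is analytic of pure dimension $n$, so $z(\cC)=Z$. Apply this to $(z,f)$ with $f\in\cR_d$, $d>0$. By the Nullstellensatz a power of $f$ lies in the ideal $(z)$ of $\mathbf{C}[z,f]$, so by homogeneity $f$ is integral over $\mathbf{C}[z]$. Since $\dim Z=n$, part 2 shows that $\cR$ has finite rank over $\mathbf{C}[z]$. The finiteness of integral closure completes the proof.
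\end{proof}

\subsection{The volume function}\label{s33}

In this subsection and in Lemmas \ref{lower} and \ref{upper}, constants may depend on the sequence, but not on $j$. Let $\phi$ be the potential of Proposition \ref{pot} on $X_j$. Put $w=|\partial\phi|^2-\phi$, and let $\xi=\nabla^{1,0}\phi$, so that $\xi f=\langle\partial f,\partial\phi\rangle$. As in (\ref{largeest}), we have $w\leq C\eta_j$ on $B_2$ and $\|w\|_{L^2(B_2)}\leq C\eta_j$.

Let $z_1,\dots,z_N\in\cR$ be nonzero and homogeneous of degrees $d_i^0>0$, with no common zero other than $o$. Choose lifts on $B_3$, denoted by the same letters, and vectors $d^{(j)}\to d^0$. Put
$$\tau_j=\eta_j+\sum_i\|\xi z_i-d_i^{(j)}z_i\|_{L^2(B_2)}.$$
Then $\tau_j\to0$, because $\xi+\overline\xi$ converges to $r\partial_r$. The letter $I$ denotes subsets of $\{1,\dots,N\}$ with $n$ elements. For $d\in\mathbf{R}^N$ near $d^0$ we write $d_I=\sum_{i\in I}d_i$, $dz_I=\bigwedge_{i\in I}dz_i$ and $\psi_i=d_i^{-1}\log|z_i|^2$.

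Any $n+1$ of the $z_i$ satisfy a polynomial relation on $\cC$. Multiply the $z_i$ by constants so that in each of these finitely many relations one coefficient dominates the sum of the others. By homogeneity, when $d=d^0$ no $n+1$ of the $\psi_i$ take the same finite value at a point of $\cC$. After a dilation we may also assume that $\max\psi_i\geq1$ on $\{\rho\geq1/4\}\subset\cC$. By compactness there is a small $\beta>0$ such that, for $d$ near $d^0$ and $j$ large,
\begin{equation}\label{corner}
\text{at each point of $B_2\cap\{\max\psi_i\geq-1\}$, at most $n$ of the $\psi_i$ are within $10\beta$ of $\max\psi_i$.}
\end{equation}
Let $\widetilde\max$ be the regularized maximum \cite[I.5.18]{De}, in which any variable at least $2\beta$ below the maximum can be dropped. For $L\geq0$ put $u_L=\widetilde\max(-L,\psi_1,\dots,\psi_N)$ on $B_2\subset X_j$.

\begin{lemma}\label{flux}
There are integers $m_I\geq0$ such that, along a subsequence, for all $L\geq0$ and $d$ near $d^0$,
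$$\int_{\{\phi<1/2\}}(dd^cu_L)^n=\vol(d):=\sum_Im_I\prod_{i\in I}d_i^{-1}.$$
Moreover $|V_j-\vol(d^{(j)})|\leq C\tau_j$. In particular, $V(\cC)=\vol(d^0)$.
\end{lemma}

\begin{proof}
By Stokes' theorem we may take $L=0$. The form $(dd^cu_0)^n$ vanishes unless $n+1$ of the variables are within $2\beta$ of the maximum. By (\ref{corner}) it is supported in the disjoint union of the sets
$$\{|\psi_i|<3\beta\text{ for }i\in I,\quad\psi_k<-3\beta\text{ for }k\notin I\}.$$
Again by (\ref{corner}), $z_I$ maps such a set properly to the polyannulus $\{|\psi_i|<3\beta\}\subset\mathbf{C}^I$. The degree $m_I$ of this map is independent of $d$. It is bounded by the gradient estimate, so we may assume that it is independent of $j$. On this set $u_0$ is the pullback of $\widetilde\max(0,(\psi_i)_{i\in I})$, whose mass on the polyannulus is $\prod_Id_i^{-1}$. This proves the formula.

Now let $d=d^{(j)}$ and $v=\log\phi$. Let $\zeta=\zeta(\phi)$ decrease from $1$ to $0$ on $\{1/2\leq\phi\leq1\}$, and put $\Phi(u)=-\int d\zeta\wedge d^cu\wedge(dd^cu)^{n-1}$. Then $\Phi(u_0)=\vol(d)$ and
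$$\Phi(v)=-\frac1n\int\zeta'(\phi)\phi^{-n}|\partial\phi|^2dV=V_j+O(\eta_j).$$
Integration by parts gives
$$\Phi(u_0)-\Phi(v)=-\sum_{k=0}^{n-1}\int d\zeta\wedge d^c(u_0-v)\wedge(dd^cu_0)^k\wedge(dd^cv)^{n-1-k}.$$
All the forms here are bounded. Let $E=|w|+\sum|\xi z_i-d_iz_i|$. Since $\widetilde\max$ commutes with adding a constant to all its variables, we have $\xi u=1+O(E)$ and $\iota_\xi dd^cu=O(E)$ for $u=u_0$. The same holds for $u=v$ by direct calculation. So the contraction of $\partial(u_0-v)\wedge\dbar\zeta\wedge(dd^cu_0)^k\wedge(dd^cv)^{n-1-k}$ with $\xi$ is $O(E)$. As $|\xi|^2=\phi+w$, this top degree form is itself $O(E)$.
\end{proof}

The next lemma is a sharp inequality between volume and capacity.

\begin{lemma}\label{cap}
Fix $d$ near $d^0$ and $A>0$. Let $L\geq1$ and $P=\{\max\psi_i<-L\}\subset B_2\subset X_j$. Suppose that $P\subset B_r$, that $|z_i(x_j)|^2\leq\frac14e^{-Ld_i}$ for all $i$, and that $|dz_I|^2\leq Ae^{-L(d_I-n)}$ on $P$ for all $I$. Then
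$$V_j\leq\vol(d)+C(\eta_j+r+L^{-1}),$$
where $C$ is independent of $j$, $r$ and $L$.
\end{lemma}

\begin{proof}
We may assume that $t=\eta_j+r$ is small. Let $D=\{\phi<1\}$. Outside a set of volume $C\eta_j$ we have $|\phi-\rho|\leq C\eta_j$, so $|D|=V_j+O(\eta_j)$.

{\it Step 1.} The functions $e^{Ld_i/2}z_i$ map $P$ properly to the unit polydisc, and the image meets the closed half polydisc. Lelong's lower bound for the volume of an analytic set gives $\sum_I\int_Pe^{Ld_I}|dz_I|^2dV\geq c$. Hence $|P|\geq ce^{-nL}$.

{\it Step 2.} Choose $C_0\geq1$ with $u_L-C_0\leq-1$ on $D$, and then a large $C_1$. Let $G'=u_L-C_0$ on $\{\phi\leq1/2\}$ and $G'=\widetilde\max(u_L-C_0,C_1(\phi-1))$ on the rest of $D$. Then $G'$ is plurisubharmonic and vanishes on $\partial D$. Also $G'\leq-L$ on $\overline P$ and $\int_D(-G')(dd^cG')^n\leq L\,\vol(d)+C$.

Let $G\geq G'$ be the largest nonpositive plurisubharmonic function on $D$ with $G\leq-L$ on $P$. Its Monge-Amp\`ere measure is supported in $\overline P$. Integrating by parts,
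$$L\int_D(dd^cG)^n\leq\int_D(-G')(dd^cG)^n\leq\int_D(-G')(dd^cG')^n.$$
By (\ref{ceg}) with $v=\phi-1$,
\begin{equation}\label{mass}
\int_D\Delta G\leq n\left(\vol(d)+C/L\right)^{1/n}|D|^{1-1/n}.
\end{equation}

{\it Step 3.} Let $f\in L^2(D)$ be holomorphic, and let $\zeta\in C_c^\infty(0,1/2)$ satisfy $\int\zeta(a)\,d(a^n)=1$. The equation $nh+ah'=1-\zeta$ has a smooth solution $h(a)$ which is constant near $0$ and vanishes at $1$. The divergence theorem for $fh(\phi)\overline\xi$ gives $\int_Df(1-\zeta(\phi)+h'(\phi)w)\,dV=0$. Hence
$$\Big|\int_Df\,dV-\int\zeta(\rho)f\,dV\Big|\leq C\eta_j\|f\|_{L^2(D)}.$$
Apply this to $f-f(x_j)$ at scale $s_j+l$, with the two weights $\zeta(a)$ and $e^{2n}\zeta(e^2a)$. By the gradient estimate, the weighted integrals at consecutive scales differ by at most $Ce^{-l}\eta_{s_j+l}\|f\|_{L^2(D)}$. This bound is trivial when $\eta_{s_j+l}$ is not small. Summing with (\ref{eta}), the mean of $f$ over $D$ is $f(x_j)+O(\eta_j\|f\|)$. The mean over $P$ is $f(x_j)+O(r\|f\|)$.

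Thus the functional $\ell$ of Theorem \ref{convex} is the mean over $D$ plus a functional of norm $O(t)$ which kills constants. The two are orthogonal. Also $|\sigma|^{2/m}$ is a constant multiple of $(1+O(\eta_j^2))dV$. Write $D_a=\{G<-a\}$. Up to this constant factor,
$$\|\ell\|_0^2\leq\frac{1+Ct^2}{|D|},\qquad\|\ell\|_t^2\geq\frac{1-Ct^2}{|D_t|},\qquad\|\ell\|_a^2\leq\frac C{|P|}\quad(a<L).$$
Theorem \ref{convex} and Step 1 give $\log(|D|/|D_t|)\leq t(n+C/L+Ct)$, so
\begin{equation}\label{layer}
|D\setminus D_t|\leq t(n+C/L+Ct)|D|.
\end{equation}

{\it Step 4.} Let $G_t=\max(G,-t)$. Then $\int|\partial G_t|^2\leq t\int\Delta G$, and $|\partial\phi|^2\leq1+C\eta_j$ on $D$. Therefore
$$nt|D_t|\leq\int_D(-G_t)\Delta\phi=\re\int_D\langle\partial G_t,\partial\phi\rangle\leq\Big(t(1+C\eta_j)\,|D\setminus D_t|\int_D\Delta G\Big)^{1/2}.$$
Inserting (\ref{mass}) and (\ref{layer}) proves the lemma.
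\end{proof}

Let $J_I=(dz_I)^{\otimes m}/\sigma$. These are uniformly bounded holomorphic functions, and $|J_I|^{2/m}$ is comparable to $|dz_I|^2$.

\begin{lemma}\label{min}
We have $V_j\geq V(\cC)-C\tau_j$. Moreover, the degrees which occur in the rings of all limit cones form a countable set.
\end{lemma}

\begin{proof}
Let $E_i=\xi z_i-d_i^{(j)}z_i$. Since $|\dbar E_i|\leq C|\nabla^{2,0}\phi|$, we have $\|\partial E_i\|_{L^2(B_{3/2})}\leq C\tau_j$. The operator $\partial\circ\iota_\xi$ acts on $(n,0)$-forms, and hence as a derivation on their powers. It sends $\sigma$ to $m(n-\xi F)\sigma$ and $dz_I$ to $d_I^{(j)}dz_I+O(\sum|\partial E_i|)$. Hence
$$\|\xi J_I-m(d_I^{(j)}-n)J_I\|_{L^2(B_{3/2})}\leq C\tau_j.$$
In particular, $J_I$ subconverges to a homogeneous element of $\cR$, possibly zero.

For $d\in\mathbf{R}^N$, give $z_i$ the weight $d_i$ and $J_I$ the weight $m(d_I-n)$. Let $\mathfrak a$ be the set of $d$ such that any two monomials in $(z,J)$ which are not orthogonal in $L^2(B_1\subset\cC)$ have the same weight. This is an affine subspace containing $d^0$, defined by finitely many equations with integer coefficients.

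The vector field $\xi-\overline\xi$ is divergence free and kills $\phi$. So $\int\zeta(\phi)(\xi f)\overline h\,dV=\int\zeta(\phi)f\,\overline{\xi h}\,dV$ for holomorphic $f,h$ and cutoff functions $\zeta$. Taking $f,h$ to be monomials, we see that $d^{(j)}$ satisfies the equations of $\mathfrak a$ up to $C\tau_j$. Thus $\mathrm{dist}(d^{(j)},\mathfrak a)\leq C\tau_j$.

Let $d\in\mathfrak a$ be near $d^0$. Monomials of different weights are orthogonal, so the ideal of relations among $(z,J)$ on $\cC$ is weighted homogeneous. Its zero set is therefore invariant under the corresponding dilations. Since $J_I$ is integral over $\mathbf{C}[z]$, it is bounded on the part of this zero set where $\max|z_i|\leq1$. Dilating, we get $|J_I|^{2/m}\leq Ce^{-L(d_I-n)}$ on $\{\max\psi_i\leq-L\}\subset\cC$. So for fixed $L$ and large $j$, Lemma \ref{cap} applies with $A$ independent of $L$ and $r\leq Ce^{-cL}$. Letting $j\to\infty$ and then $L\to\infty$ gives
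$$\vol(d)\geq V(\cC)=\vol(d^0).$$
Together with Lemma \ref{flux}, this proves the first statement.

The function $\vol$ is convex on $\mathbf{R}^N_{>0}$, so $d^0$ minimizes it on $\mathfrak a\cap\mathbf{R}^N_{>0}$. Let $d$ be another minimizer, and fix $I$ with $m_I>0$. Strict convexity of $\prod_Id_i^{-1}$ gives $d_i=d_i^0$ for $i\in I$. The functions $z_i$, $i\in I$, are algebraically independent on $\cC$, because their image contains a polyannulus. Each other $z_k$ satisfies a relation with them which is homogeneous for both $d$ and $d^0$. As $\cR$ is a domain, two different powers of $z_k$ occur in it, and so $d_k=d_k^0$. Thus $d^0$ is determined by $\mathfrak a$ and the integers $m_I$, for which there are countably many choices. Any nonconstant homogeneous element of $\cR$ can be included among the $z_i$.
\end{proof}

\subsection{Decay of the volume defect}

\begin{lemma}\label{lower}
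For every $\delta>0$ we have $V_j\geq V(\cC)-C\eta_j^{1-\delta}$ along a subsequence.
\end{lemma}

\begin{proof}
By Lemma \ref{min} it suffices to choose $z$, its lifts and $d^{(j)}$ so that $\tau_j\lesssim\eta_j$, with $\varepsilon$ arbitrarily small. We use the potential $\phi$ of (\ref{large}), which changes $\xi$ on $B_2$ by $\lesssim\eta$. Let $\mathcal T f=\Pi(\phi f)$, acting on the holomorphic functions in $L^2(D_R,\nu)$. Since $R-\phi$ vanishes on $\partial D_R$, the operator $R-\mathcal T$ is compact.

Let $\mathcal Tf=(n+d)f$ with $\|f\|=1$ and $d$ bounded. Let $\zeta=\zeta(\phi)$ equal $1$ for $\phi\leq R/3$ and $0$ for $\phi\geq R/2$. Then
$$u=(\phi-n-d)f-\dbar^*_\nu(\zeta f\dbar\phi)$$
is orthogonal to the holomorphic functions. On $\{\phi<R/3\}$ we have $u=\xi f-d\cdot f-wf$, and so $|\dbar u|\lesssim|\nabla^{2,0}\phi|(|f|+|\nabla f|)$ there.

Following \cite{BC}, let $\beta=c/\sqrt R$ and apply Theorem \ref{hor} to $ue^{-\beta\phi}$ with the weight $e^{-(1-\beta)\phi}$. If $c$ is small, the term containing $\beta u\dbar\phi$ can be absorbed. By (\ref{largeest}) and (\ref{sup}),
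$$\int|u|^2e^{-\beta\phi}\nu\leq C\int|\dbar u|^2e^{-\beta\phi}\nu\lesssim\eta^2+e^{-\beta R/3}\lesssim\eta^2.$$
Hence $\|\xi f-d\cdot f\|_{L^2}\lesssim\eta$ on each fixed ball. In particular, limits of such eigenfunctions are homogeneous elements of $\cR$.

It remains to show that the nonconstant limits have no common zero $y\neq o$; finitely many of them then serve as $z$. Choose $h\in\cR$ with $h(y)\neq h(o)$. Cut off a lift of $h$ far from $o$, and correct it by Theorem \ref{hor} with the weight $e^{-\phi/2}$. This gives holomorphic functions $h_j$ on $D_R$ with $\int|h_j|^2e^{-\phi/2}dV\leq C$ and $|h_j(y_j)-h_j(x_j)|\geq c$, where $y_j\to y$. Since $\langle\mathcal Th_j,h_j\rangle\leq C$, the function $h_j$ lies within $C\Lambda^{-1/2}$ of the span of the eigenfunctions with eigenvalue at most $\Lambda$. The number of these is bounded in terms of $\Lambda$, as in Lemma \ref{ring}(2). For large $\Lambda$, one of them therefore has a limit which separates $y$ from $o$.
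\end{proof}

\begin{lemma}\label{upper}
Suppose that $L_j\to\infty$ and $\max\{\eta_s~|~s_j\leq s\leq s_j+L_j\}\to0$. Then $V_j\leq V(\cC)+C(\eta_j+L_j^{-1})$ along a subsequence.
\end{lemma}

\begin{proof}
Write $L=L_j$, and $\|f\|_t^2=e^{2nt}\int_{B_{e^{-t}}}|f|^2dV$ for integers $t\geq-1$. Steps 1 and 2 follow the method of \cite{DS}.

{\it Step 1.} Let $\Lambda_i(j,t)$ be the $i$-th eigenvalue of $\|\cdot\|_{t+1}^2$ with respect to $\|\cdot\|_t^2$, on holomorphic functions on $B_{e^{-t}}$. Suppose $0\leq t_j\leq L$ and the scales $s_j+t_j$ give a limit cone $\cC'$. By the min-max principle and Lemma \ref{ring}(1), $\Lambda_i(j,t_j)$ tends to $e^{-2d}$, where $d$ is the $i$-th degree of $\cR(\cC')$. In particular $\sup_t|\Lambda_i(j,t+1)-\Lambda_i(j,t)|\to0$. If $\Lambda_i(j,t_j)$ and $\Lambda_i(j,0)$ had different limits, every intermediate value would arise from a limit cone, contrary to Lemma \ref{min}. So all these cones have the same degrees as $\cC$, with the same multiplicities.

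{\it Step 2.} Let $\mu$ be a number which is not a degree. For large $j$, holomorphic $f$ and $-1\leq t\leq L$,
\begin{equation}\label{three}
\|f\|_{t+1}\geq e^{-\mu}\|f\|_t\quad\Longrightarrow\quad\|f\|_{t+2}\geq e^{-\mu}\|f\|_{t+1}.
\end{equation}
Indeed, $\log\|f\|_t$ is convex on a cone, so a limit of counterexamples would be homogeneous of degree $\mu$.

Let $\cP^\mu$ be spanned by lifts, on $B_{e^2}$, of a basis of $\bigoplus_{d<\mu}\cR_d$. By (\ref{three}) its elements satisfy $\|f\|_{t+1}\geq e^{-\mu}\|f\|_t$ for $-1\leq t\leq L$. Let $\cF^\mu$ consist of the $L^2$ holomorphic functions on $B_e$ whose restriction to $B_{e^{-L}}$ is orthogonal to the first $\dim\cP^\mu$ eigenfunctions of Step 1. By (\ref{three}) its nonzero elements satisfy $\|f\|_{t+1}<e^{-\mu}\|f\|_t$ for $-1\leq t\leq L$. So $\cP^\mu$ and $\cF^\mu$ are complementary. The two projections are uniformly bounded, since no nonzero element of $\bigoplus_{d<\mu}\cR_d$ satisfies $\|f\|_0\leq e^{-\mu}\|f\|_{-1}$.

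Choose $q\geq q_0$ such that $\cR$ is generated in degrees at most $q$. Let $\delta>0$ be small. For each degree $0<d\leq q$ put $W_d=\cP^{d+\delta}\cap\cF^{d-\delta}$. Then $\dim W_d=\dim\cR_d$, and
$$e^{-d-\delta}\|f\|_t\leq\|f\|_{t+1}\leq e^{-d+\delta}\|f\|_t\qquad\text{for }f\in W_d,\ -1\leq t\leq L.$$
For $t_j\leq L/2$, a $\|\cdot\|_{t_j}$-orthonormal basis of $W_d$ therefore subconverges to a basis of $\cR_d(\cC')$. Let $z_1,\dots,z_N$ consist of such bases for $t_j=0$, normalized as in Section \ref{s33}, and take $d=d^0$.

{\it Step 3.} Let $t=cL$ with $c$ small, and $P=\{|z_i|<e^{-td_i}\text{ for all }i\}$. Suppose $y\in P$ and $e^{-t'-2}\leq d_\omega(x_j,y)\leq e^{-t'-1}$ with $t'\leq t$. By Step 2 and Lemma \ref{ring}(3), some $W_d$ contains an $f$ with $\|f\|_{t'}=1$ and $|f(y)|\geq C^{-1}$. Hence $1\leq Ce^{(d+\delta)t'-dt}$. Since $d\geq1$, we conclude that
\begin{equation}\label{inball}
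P\subset B_r,\qquad r=Ce^{-(1-\delta)t}.
\end{equation}
Also $|z_i(x_j)|\leq Ce^{-(d_i-\delta)L}\leq\frac12e^{-td_i}$.

Fix $I$ and let $k=m(d_I-n)$. Choose $\gamma>0$, independent of $\delta$, such that $[k-\gamma,k+\gamma]$ contains no degree except possibly $k$. By Step 2,
$$J_I=f_-+f_0+f_+,$$
where $f_-\in\cP^{k-\gamma}$, $f_+\in\cF^{k+\gamma}$, $f_0$ is a polynomial of weighted degree $k$ in $z$, and all norms and coefficients are bounded. By the gradient estimate, $\|J_I\|_L+\|f_0\|_L\leq Ce^{-(k-C_2\delta)L}$, with $C_2$ independent of $\delta$. Hence
$$e^{-(k-\gamma)L}\|f_-\|_0\leq\|f_-\|_L\leq Ce^{-(k-C_2\delta)L},$$
and $\|f_-\|_0\leq Ce^{-\gamma L/2}$ if $\delta$ is small. By (\ref{inball}), on $P$ we have
$$|J_I|\leq C\left(e^{-\gamma L/2}+e^{-kt}+e^{-(k+\gamma)(1-\delta)t}\right)\leq Ce^{-kt},$$
if $c$ and $\delta$ are small. So Lemma \ref{cap} applies with $2t$ in place of $L$. Since $\vol(d^0)=V(\cC)$, the lemma follows.
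\end{proof}

\begin{proposition}\label{lp}
For every $p>1$ there is $C_p$ such that $\sum_s\eta_s^p\leq C_p$.
\end{proposition}

\begin{proof}
The set $\mathcal V$ of densities $V(\cC)$ of limit cones is finite. Otherwise there are $v_j\in\mathcal V$ with $v_j\to v$ and $v_j\neq v$. Choose spaces and lengths as in Lemma \ref{upper} with $|V_j-v_j|+\eta_j^{1/2}+L_j^{-1}\leq|v_j-v|/j$. This contradicts Lemmas \ref{lower} and \ref{upper}.

Fix a small $\delta>0$. Arguing by contradiction with the same two lemmas, we find $\eta_*>0$ such that if $L\geq\eta_*^{-1}$ and $\eta_l\leq\eta_*$ for $s\leq l\leq s+L$, then
\begin{equation}\label{loj}
\mathrm{dist}(V_s,\mathcal V)\leq\eta_s^{1-\delta}+L^{-1+\delta}.
\end{equation}
The scales with $\eta_s\leq\eta_*$ form a bounded number of intervals. Let $[s_0,s_1]$ be one of them, possibly with $s_1=\infty$. If $\eta_*$ is small, the element of $\mathcal V$ nearest to $V_s$ is the same for all $s\in[s_0,s_1-\eta_*^{-1}]$.

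Put $E(L)=\sum_{s_0+L\leq s\leq s_1-L}\eta_s^2$. If $E(3L)\neq0$, choose $s_-\in[s_0+L,s_0+2L]$ and $s_+\in[s_1-2L,s_1-L]$ with $\eta_{s_\pm}^2\leq E(L)/L$. If $s_1=\infty$, let $s_+\to\infty$ instead. The definition of $\eta_s$ and (\ref{loj}) give, for $L\geq\eta_*^{-1}$,
$$E(3L)\leq C(V_{s_+}-V_{s_-})+Ce^{-\alpha L}\leq C\left(E(L)/L\right)^{(1-\delta)/2}+CL^{-1+\delta}.$$
By induction $E(L)\leq CL^{-1+2\delta}$. By H\"older's inequality, for $p\leq2$ the scales at distance between $L$ and $3L$ from the ends contribute at most $CL^{1-p(1-\delta)}$ to $\sum\eta_s^p$. Choose $\delta$ with $p(1-\delta)>1$ and sum over $L=3^k$.
\end{proof}

\section{The complex Hessian estimate}\label{s4}

\subsection{A monotonicity formula}

We use the notation (\ref{large}), and write $\|\cdot\|$ for the norm of $L^2(D_R,\nu)$. Functions $u$ are rescaled like potentials. For real $u$, define at scale $s$
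$$\cN_s(u)=\inf\left\{\|u-\re f\|~\big|~f\in L^2(D_R)\text{ holomorphic}\right\}.$$
We call $s$ {\it good} if $\eta_s$ is below a small threshold depending on $\varepsilon$. By (\ref{eta}), the domains $D_R$ of the good scales decrease as $s$ increases.

\begin{lemma}\label{mono}
If $s$ and $s+1$ are good and $u$ is real and harmonic, then $\cN_{s+1}(u)\leq(1+\mu_s)\cN_s(u)$, where $\mu_s\lesssim y_{s'}+y_{(s+1)'}+\eta_s^2$.
\end{lemma}

\begin{proof}
For $1\leq k\leq e^2$ put
$$H(k)=\inf_fk^{n+2}\int_{D_R}(u-\re f)^2e^{-k\phi}dV.$$
The functions $b$ used at the two scales differ by a harmonic function of size $\lesssim\eta^2$. So the potentials differ by $\lesssim y_{s'}+y_{(s+1)'}+\eta^2$, and it suffices to compare $H(e^2)$ with $H(1)=\cN_s(u)^2$. The function $H$ is Lipschitz. We estimate its derivative at $k=1$; other values of $k$ reduce to this by rescaling.

Let $v$ be the component of $u$ orthogonal to the real parts of holomorphic functions. Then $v$ is harmonic, $\Pi v=0$, $H=\|v\|^2$, and $-H'\geq\int(\phi-n-2)v^2\nu$. For real functions put
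$$\cL f=-\Delta f+\re\langle\partial\phi,\partial f\rangle,\qquad\cE(f)=\int_{D_R}|\partial f|^2\nu,\qquad Q(f)=\frac{\cE(f)}{1-\lambda}-\|f-\Pi f\|^2.$$
Then $\cL$ is the operator associated with $\cE$, and $Q\geq0$ by Theorem \ref{hor}.

Let $\zeta=(1-e^{(\phi-R/2)/4})^+$. Since $v$ is harmonic and $\cL\phi=|\partial\phi|^2-n$, integration by parts gives
$$2\cE(\zeta v)=\int\left((\zeta^2-2\zeta\zeta'+2\zeta'^2)|\partial\phi|^2-n\zeta^2\right)v^2\nu.$$
Here $\zeta'=-(1-\zeta)/4$ where $\zeta>0$, so the coefficient of $|\partial\phi|^2=\phi+w$ is at most $1-\frac78(1-\zeta)$. Since $\Pi v=0$, we also have $\|\zeta v-\Pi(\zeta v)\|^2\geq\|v\|^2-2\int(1-\zeta)v^2\nu$. Therefore
$$Q(\zeta v)\leq2(1-\lambda)Q(\zeta v)\leq\int\Big(\phi-n-2+w^++2\lambda+(1-\zeta)\big(2n+4-\tfrac78\phi\big)\Big)v^2\nu.$$
The last term in the bracket is at most $-(1-\zeta)+Ce^{-R/8}$. We obtain
\begin{equation}\label{diss}
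-H'\geq\mathcal D-C(\sup w^++\eta^2)H,\qquad\mathcal D:=Q(\zeta v)+\int(1-\zeta)v^2\nu\geq0.
\end{equation}
The lemma follows from (\ref{largeest}).
\end{proof}

We now apply (\ref{diss}) to $\Psi$ itself. Put $Y_s=\cN_s(\Psi)$.

\begin{lemma}\label{cubic}
There is $c_n$ such that, with $\bar\eta_s=\eta_s^{1-c_n\varepsilon}$, if $s$ and $s+1$ are good then
$$Y_{s+1}\leq\bar\eta_s,\qquad Y_{s+1}+\bar\eta_s^{-2}Y_{s+1}^3\leq Y_s+\bar\eta_s^2.$$
\end{lemma}

\begin{proof}
Take $u=\Psi$ in the previous proof, so that $\|v\|\lesssim\eta$. Let $\psi=b+\Psi-n$. Since $\phi=b-\Psi$,
$$\cL\psi-\psi=-\Psi+E,\qquad E=|\partial b|^2-b-|\partial\Psi|^2,\qquad\int_{D_R}|E|\,dV\lesssim\eta^2.$$
We claim that $Q(\psi)\lesssim\eta^2$. In the following integrations by parts we insert a cutoff function near $\{\phi=R/2\}$, which causes errors $\lesssim e^{-R/8}$. First,
$$Q(\psi)=\int(E-\Psi)\psi\,\nu+\|\Pi\psi\|^2+\frac{\lambda}{1-\lambda}\cE(\psi).$$
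Next, $\psi=\cL\phi+2\Psi-w$ and $\|2\Psi-w\|\lesssim\eta$. Finally $(\cL\phi)\nu=\Delta(e^{-\phi})dV$, so up to the cutoff errors $\cL\phi$ is orthogonal to all harmonic functions. This gives $|\int\Psi\psi\,\nu|\lesssim\eta^2$ and $\|\Pi\psi\|\lesssim\eta$, and proves the claim.

For the bilinear form associated with $Q$ we have
$$Q(\psi,\zeta v)=\int\Big(-\Psi+E+\frac{\lambda}{1-\lambda}\cL\psi+\re\Pi\psi\Big)\zeta v\,\nu.$$
Now $\int\Psi v\,\nu=\|v\|^2$ and $\int(\re\Pi\psi)v\,\nu=0$. We bound the term containing $E$ by (\ref{sup}), and the left side by the Cauchy-Schwarz inequality for $Q\geq0$. The result is
$$\|v\|^2\lesssim\eta\sqrt{\mathcal D}+\eta^2\|v\|.$$
By (\ref{diss}), $Y(k)=\sqrt{H(k)}$ satisfies $kY'\leq-\bar\eta^{-2}Y^3+\bar\eta^2$ and $Y\leq\bar\eta$, for suitable $c_n$. In particular $Y(k)\geq Y(e^2)-2\bar\eta^2$. Changing $b$ and $\phi$ to those of scale $s+1$ increases $Y(e^2)$ by $\lesssim\eta^2$. Integrating in $k$ and increasing $c_n$ gives the lemma.
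\end{proof}

\begin{proposition}\label{sum}
If $\varepsilon$ is small in terms of $n$, then $\sum\mu_s\leq C$, the sum being over all $s$ such that $s$ and $s+1$ are good.
\end{proposition}

\begin{proof}
Raising the inequality of Lemma \ref{cubic} to the power $2/3$ gives
$$Y_{s+1}^{2/3}+c\,\bar\eta_s^{-2}Y_{s+1}^{8/3}\leq Y_s^{2/3}+\bar\eta_s^{4/3}.$$
The good scales form a bounded number of intervals. So Proposition \ref{lp} gives $\sum\bar\eta_s^{-2}Y_s^{8/3}\leq C$. By Young's inequality,
$$Y_s\bar\eta_s^{-1/50}\leq\bar\eta_s^{-2}Y_s^{8/3}+\bar\eta_s^{\,1.16},$$
and the right side is summable. Since $y_s\leq CY_s+\bar\eta_s^2$, we obtain $\sum y_s\eta_s^{-1/100}\leq C$. By (\ref{eta}), the map $s\mapsto s'$ is boundedly many-to-one, and $\eta_{s'}\lesssim\eta_s$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem B.1}\label{s42}

We may assume that $u$ is real. The rescaling made before (\ref{as}) multiplies $\|u\|_{L^\infty}$ by at most $CM^{\delta_0}$. So it suffices to bound $|\ddbar u|(x)$ when $\|u\|_{L^\infty}+[\Delta u]_\alpha\leq1$ for the rescaled metric. Integration against a cutoff function shows that $A=\Delta u(x)$ is bounded.

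At a good scale $s$, solve $\Delta u_s'=\Delta u-A$ on $B_{2\sqrt R}$ with zero boundary values. Then $|u_s'|\lesssim e^{-\alpha s}\leq\eta_s^2$, and
$$u_s=u-\frac An\phi-u_s'$$
is harmonic. Potentials differ by real parts of holomorphic functions, so Lemma \ref{mono} gives
$$\cN_{s+1}(u_{s+1})\leq(1+\mu_s)\cN_s(u_s)+\eta_s^{3/2}$$
for consecutive good scales. The first good scale is bounded, and $\cN_s(u_s)\leq C$ there. There are boundedly many gaps between good scales. Each has bounded length, and $R$ is bounded at its ends. So across a gap $\cN_s(u_s)+1$ grows by at most a bounded factor. Propositions \ref{lp} and \ref{sum} now give $\cN_s(u_s)\leq C$ for all good $s$.

All large $s$ are good, and the rescaled metrics converge smoothly to the Euclidean metric because $x\in X_{reg}$. For large $s$, the classical interior estimates give
$$\Big|\ddbar u-\frac An\omega\Big|(x)\leq C(n)\,\cN_s(u_s)+o(1).$$
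This completes the proof. \qed

\section{K\"ahler-Ricci flow on varieties with log terminal singularities}\label{s5}

Let $\hat\varphi$ be the potential of a weak K\"ahler-Ricci flow. After a shift in time, we may assume that $\hat\varphi$ is smooth on $[0,T]\times X_{reg}$ and that $\hat\varphi$, $\partial_t\hat\varphi$ are bounded there. We have to bound the Ricci curvature on $[t_0,T]$ for a given $t_0>0$. Interpolating between K\"ahler forms at times $0$ and $T$ and changing $\Omega$, we may assume that the reference forms are $\theta+t\chi$ and are K\"ahler for $t\in[0,T]$.

\subsection{Delayed Monge-Amp\`ere flows}

Choose uniformly bounded smooth functions $g_i$ on $X$ which converge to $\partial_t\hat\varphi(0)$ on $X_{reg}$ and satisfy $\int e^{g_i}\Omega=\int\theta^n$. Solve $(\theta+\ddbar\varphi_0^i)^n=e^{g_i}\Omega$. By \cite{EGZ1} and \cite{GZ1}, we can normalize the solutions so that $\varphi_0^i\to\hat\varphi(0)$ uniformly.

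Choose smooth monotone functions $\varrho,\varsigma$ of $t$ with $(\varrho,\varsigma)=(0,1)$ for $t\leq0$ and $(\varrho,\varsigma)=(t,0)$ for $t\geq1/i$, such that $|\varrho'|\leq2$ and $|\varsigma'|\leq2i$. Put
$$\theta_t=\theta+\varrho(t)\chi,\qquad\Omega_t=e^{\varsigma(t)g_i}\Omega,\qquad\omega_t=\theta_t+\ddbar\varphi_t.$$
For $0<\tau\leq1/i$ let $\partial_t^\tau f=(f_t-f_{t-\tau})/\tau$. Let $\partial_t^0=\partial_t$ and $\Box_\tau=\partial_t^\tau-\Delta_{\omega_t}$. We consider on $(-\infty,T]$ the equation
\begin{equation}\label{delay}
\partial_t^\tau\varphi=\log\frac{\omega_t^n}{\Omega_t},\qquad\varphi_t=\varphi_0^i\ \text{ for }t\leq0.
\end{equation}
For $\tau>0$ this is the Ricci iteration of \cite{Ru} with a continuous time parameter. It implies
\begin{equation}\label{delayric}
\partial_t^\tau\omega=-\Ric(\omega_t)+\gamma_t,\qquad\gamma_t=\partial_t^\tau\theta_t-\ddbar\log\Omega_t.
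\end{equation}
The form $\gamma_t$ is smooth on $X$ and vanishes for $t\geq2/i$. We write $S=\tr_\omega\dot\omega$. Constants $C$ are independent of $i$ and $\tau$, and constants $C_i$ are independent of $\tau$.

Fix a function $\psi$ which is smooth on $X_{reg}$, tends to $-\infty$ at $X_{sing}$, and is $\theta_t$-plurisubharmonic for all $t$. Then $\Delta(\psi-\varphi)\geq-n$. Adding small multiples of $\psi-\varphi$ justifies the maximum principle for functions on $X_{reg}$ which are bounded above.

\begin{lemma}\label{basic}
If $\tau>0$ is small in terms of $i$, then (\ref{delay}) has a solution which is $C^1$ in $t$ with values in $C^\infty(X_{reg})$. Each $\omega_t$ is admissible, and
\begin{equation}\label{basicest}
|\varphi|+|\dot\varphi|\leq C,\qquad\tr_\omega\theta+|\nabla\dot\varphi|\leq C_i.
\end{equation}
\end{lemma}

\begin{proof}
Given $\varphi_{t-\tau}$, equation (\ref{delay}) has a unique bounded solution $\varphi_t$ by \cite{EGZ1}. It is smooth on $X_{reg}$, with local estimates uniform in $t$, by \cite[Appendix B]{BBEGZ} and Evans-Krylov theory.

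For small $h$ of either sign put $\beta=C|h|$, so that $\theta_t\geq(1-\beta)\theta_{t+h}+c\beta\theta$. By concavity of $\log\det$, the function $(1-\beta)\varphi_{t+h}+c\beta\varphi_0^i$ is a subsolution of (\ref{delay}) up to an error $C|h|+C|\varsigma(t+h)-\varsigma(t)|$. The comparison principle, applied step by step, gives $\varphi_{t+h}\leq\varphi_t+C|h|(1+\|\varphi_{t+h}\|_{L^\infty})$. Hence $\varphi$ is uniformly bounded and uniformly Lipschitz in $t$. The difference quotients in $t$ solve linear elliptic equations on $X_{reg}$. They converge locally smoothly, since the linearized equation has at most one bounded solution.

Suppose that $\omega_{t-\tau}\geq C_i^{-1}\theta$. If $\tau$ is small, (\ref{delayric}) gives $\Ric(\omega_t)\geq-\omega_t/\tau$. So $\omega_t$ is admissible, and $\tr_{\omega_t}\theta$ is bounded. The function $\omega\mapsto\log\tr_\omega\theta$ is convex on positive forms. Combining this with (\ref{delayric}) and the Chern-Lu inequality, we get $\Box_\tau\log\tr_\omega\theta\leq C_i\tr_\omega\theta$. Hence, for large $A$ depending on $i$,
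$$\Box_\tau(\log\tr_\omega\theta-A\varphi)\leq C_i-\tr_\omega\theta.$$
The constants here do not depend on the assumed lower bound. The maximum principle and induction give $\tr_\omega\theta\leq C_i$, provided that $\omega_0$ dominates a multiple of $\theta$.

To check this last point (compare \cite{CCHSTT}), let $u_\beta$ solve $(\theta+\ddbar u_\beta)^n=e^{\beta u_\beta}\Omega_0$. For large $\beta_0$, the metric of $u_{\beta_0}$ has Ricci curvature at least $-\beta_0$, so it is admissible. Starting from it, solve $\partial_t^\tau u+\beta u=\log((\theta+\ddbar u)^n/\Omega_0)$ at the times $\tau,2\tau,\dots$. By comparison, $u$ and $\partial_t^\tau u$ are bounded independently of $\tau$ and of $\beta\in(0,1]$, and $u\to u_\beta$. The induction above applies to this iteration and gives $\theta+\ddbar u_\beta\geq C_i^{-1}\theta$. Now let $\beta\to0$.

For the gradient, write locally $\dot\omega=\ddbar u$, where $u-\dot\varphi$ is smooth on $X$. Then $\Box_\tau u$ is smooth on $X$, with derivatives bounded by $C_i$. Thus $\Delta u$ is bounded, and so is $|\nabla u|$. The expression $|\partial u|_\omega^2$ is jointly convex in $(\partial u,\omega)$. So (\ref{delayric}) and the Bochner formula give
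$$\Box_\tau|\partial u|^2\leq-c|\nabla^2u|^2+C_i(1+|\partial u|^2),\qquad\Box_\tau u^2\leq C_i-2|\partial u|^2.$$
Smooth cutoff functions $\zeta$ on $X$ have bounded gradient and Laplacian, since $\theta\leq C_i\omega$. The maximum principle for $\zeta^2|\partial u|^2+Au^2$ completes the proof.
\end{proof}

\begin{lemma}\label{finite}
For fixed $i$ and small $\tau>0$, $|\dot\omega|_\omega$ is bounded on $(-\infty,T]\times X_{reg}$.
\end{lemma}

\begin{proof}
Suppose that this holds up to time $k\tau$, and let $t\leq(k+1)\tau$. Then $\varphi_{t-\tau}$ and $\dot\varphi_{t-\tau}$ have bounded Laplacian for $\omega_0$, so they are Lipschitz for $\omega_0$. By Lemma \ref{holder} they are uniformly H\"older for $\omega_t$. The functions $\varphi_t$ and $\dot\varphi_t$ have bounded Laplacian for $\omega_t$, so they are Lipschitz for $\omega_t$. Hence $\log(\omega_t^n/\Omega_t)=\partial_t^\tau\varphi$ and $S=\partial_t^\tau\dot\varphi+\partial_t\log\Omega_t$ are uniformly H\"older for $\omega_t$. By Theorem \ref{sob} and (\ref{basicest}), Theorem B.1 applies to the local potentials of $\dot\omega_t$ on balls of a small fixed radius.
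\end{proof}

\subsection{Estimates}

We call a solution of (\ref{delay}) with $\tau=0$ {\it regular} if it is smooth on $X_{reg}$, satisfies (\ref{basicest}), and has $|\dot\omega|$ and $|\nabla S|$ bounded. Its time slices are admissible by (\ref{delayric}).

\begin{lemma}\label{lip}
Let $\tau\geq0$ and let $K\tau$ be small. Suppose that on $[t-2/K,t]$ the metrics are admissible, $S$ is bounded, and
$$\Ric\geq-K\omega,\qquad|\partial_t^\tau\omega|\leq K,\qquad|\Box_\tau S|\leq K^2.$$
If $|S|\leq K$ on $[t-2/K,t-1/K]$, then $|\nabla S|\leq C(n)K^{3/2}$ at time $t$.
\end{lemma}

\begin{proof}
Let $\tau>0$, and consider $l$ consecutive metrics $\omega_{t'},\omega_{t'+\tau},\dots$ in the time interval. Let $f_a$ be obtained from $f_0$ by running their heat flows one after another for a total time $a$, and let $P_{a,a'}$ be the evolution operators. The Bakry-\'Emery estimate gives
$$\|f_0\|_{L^\infty}^2\geq P_{a,0}f_0^2-f_a^2=2\int_0^aP_{a,a'}|\partial f_{a'}|^2\,da'\geq c\,a\,e^{-CKa}|\partial f_a|^2.$$
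The resolvent $(1-\tau\Delta)^{-1}$ is the average of the heat semigroup over an exponentially distributed time of mean $\tau$. Averaging, the product of the $l$ resolvents maps $L^\infty$ to Lipschitz functions with norm at most $C(l\tau)^{-1/2}$. Now iterate $S_t=(1-\tau\Delta)^{-1}(S_{t-\tau}+\tau\Box_\tau S)$ for $\lceil1/(K\tau)\rceil$ steps.

If $\tau=0$, solve $\Box_hS^h=\Box_0S$ with a small step $h$ and the same initial value. The functions $S^h-S$ are bounded, and $\Box_h(S^h-S)\to0$ locally uniformly on $X_{reg}$. The barrier $\psi-\varphi$ shows that $S^h\to S$ locally uniformly. The first case applies to $S^h$.
\end{proof}

The next lemma is Perelman's noncollapsing theorem \cite{Pe} in our setting.

\begin{lemma}\label{noncol}
Consider a regular solution on $[t_1,t_2]$, where $A^{-1}\leq t_2-t_1\leq A$ and $|\gamma|+|\dot\gamma|+|\dot\theta_t|+|\nabla\dot\varphi|\leq A$. If $K\geq1$ and $|\dot\omega|\leq AK$ at time $t_2$, then at that time every ball of radius $K^{-1/2}$ has volume at least $\kappa K^{-n}$. Here $\kappa>0$ depends only on $A$, the total volumes and the constants of Theorem \ref{sob}.
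\end{lemma}

\begin{proof}
Let $a=K^{-1}+t_2-t$. For probability measures $\nu=e^{-f}dV_t$ put
$$\cF=\int(|\partial f|^2-S)\nu,\qquad\mathcal W=a\cF+\int f\nu-n\log a,\qquad\mu(t)=\inf_\nu\mathcal W.$$
Since $S=\Delta\dot\varphi+\tr_\omega\dot\theta_t$, integration by parts gives $\int|\partial f|^2\nu\leq2\cF+C$. Theorem \ref{sob} then gives $\mu(t_1)\geq-C$.

At each time there is a minimizer, and $v=e^{-f/2}$ is bounded by Moser iteration. For small $\beta$, its equation gives $\Delta(v+\beta)\leq C'\log(1/\beta)(v+\beta)$. A chain of weak Harnack inequalities yields $v+\beta\geq\exp(-C'\sqrt{\log(1/\beta)})$, so $\inf v>0$. Thus $f$ is Lipschitz with bounded Laplacian, and $\nabla^2f\in L^2$ by the Bochner formula. This justifies the integrations by parts below. The function $a(2\Delta f-|\partial f|^2-S)+f$ is constant. Pairing its gradient with that of $f$ gives
\begin{equation}\label{el}
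a\int\left(|\nabla^{2,0}f|^2+|\ddbar f|^2+\Ric(\partial f,\dbar f)+\re\langle\partial S,\partial f\rangle\right)\nu=\int|\partial f|^2\nu.
\end{equation}

Differentiate $\mathcal W$ with $\nu$ fixed, so that $\dot f=S$. Since $\Box_0S=-|\dot\omega|^2+\tr_\omega\dot\gamma$,
$$\dot{\mathcal W}=a\int\left(-\dot\omega(\partial f,\dbar f)+\re\langle\partial S,\partial f\rangle+|\dot\omega|^2-\tr_\omega\dot\gamma\right)\nu-\cF+\int S\nu+\frac na.$$
This formula also shows that $\mu$ is Lipschitz. As $\dot\omega$ is closed, $\int\langle\dot\omega,\ddbar f\rangle\nu=\int(\dot\omega(\partial f,\dbar f)-\re\langle\partial S,\partial f\rangle)\nu$. At a minimizer, (\ref{el}) and $\Ric=\gamma-\dot\omega$ therefore give
\begin{align*}
\dot{\mathcal W}&=a\int\left(|\nabla^{2,0}f|^2+|\ddbar f-\dot\omega|^2+\gamma(\partial f,\dbar f)-\tr_\omega\dot\gamma\right)\nu-2\cF+\frac na\\
&\geq\frac an\cF^2-(2+Ca)\cF+\frac na-C\geq-C.
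\end{align*}
Hence $\mu(t_2)\geq\mu(t_1)-C\geq-C$. Test $\mathcal W$ at time $t_2$ with a cutoff function of a ball $B$ of radius $K^{-1/2}$. Since $|\Ric|+|S|\leq CK$, volume comparison gives $\mu(t_2)\leq C+\log(K^n|B|)$.
\end{proof}

\begin{lemma}\label{improve}
Let $K\geq1$. Suppose that at some time $\omega$ is admissible, all balls of radius $K^{-1/2}$ have volume at least $A^{-1}K^{-n}$, and
$$|\varphi|+\Big|\log\frac{\omega^n}{\Omega}\Big|+\tr_\omega\theta+|\nabla\dot\varphi|\leq A,\qquad|\Ric|\leq AK,\qquad|\nabla S|\leq AK^{3/2}.$$
Then $|\dot\omega|\leq C(A)K^{7/8}$ at that time.
\end{lemma}

\begin{proof}
Since $\theta\leq A\omega$, each ball of a small fixed radius lies in one of finitely many Stein charts. On such a chart $|F|\leq C$ and $|\Delta F|\leq CK$, so $|\nabla F|\leq CK^{1/2}$. Let $r=cK^{-3/4}$. If $c$ is small, $r^{-2}\omega$ satisfies the hypotheses of Theorem B.1 with $\alpha=1$ and $M=CK^{3/2}$. A local potential $u$ of $\dot\omega$ has $|\nabla u|\leq C$ and $\Delta u=S$. Applying the theorem to $u-u(x)$ with $\delta_0=1/12$, we get
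$$|\dot\omega|(x)\leq CK^{1/8}\left(r^{-1}+rK^{3/2}\right)\leq CK^{7/8}.$$
\end{proof}

\subsection{The Ricci curvature bound}

\begin{proposition}\label{exist}
For each $i$, equation (\ref{delay}) with $\tau=0$ has a regular solution on $(-\infty,T]$.
\end{proposition}

\begin{proof}
Let $K$ be large in terms of $i$. Let $T_\tau\in[0,T]$ be the largest time up to which the solution of Lemma \ref{basic} satisfies $|\dot\omega|\leq K$. By Lemma \ref{finite} there is $T_\tau'\in[T_\tau,T_\tau+\tau]$, larger than $T_\tau$ unless $T_\tau=T$, such that $|\partial_t^\tau\omega|+|\Ric|\leq CK$ up to time $T_\tau'$. Differentiating (\ref{delayric}) gives $\partial_t^\tau\dot\omega=\ddbar S+\dot\gamma$. Hence
$$\Box_\tau S=\tr_\omega\dot\gamma+\tau^{-1}\left(\tr_{\omega_t}-\tr_{\omega_{t-\tau}}\right)\dot\omega_{t-\tau}=O(K^2).$$
By Lemma \ref{lip}, $|\nabla S|\leq CK^{3/2}$ up to time $T_\tau'$.

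Let $\tau\to0$ along a sequence with $T_\tau\to T_*$. Before time $T_*$ the metrics are uniformly equivalent to $\omega_0$, and $\log(\omega^n/\Omega)$ is uniformly Lipschitz in space and time. By Evans-Krylov theory and Schauder estimates, the metrics subconverge locally uniformly on $X_{reg}$ to those of a regular solution on $(-\infty,T_*)$. Apply Lemma \ref{noncol} to it with $t_1=-1$. We get the lower bound $\kappa_iK^{-n}$ for the volume of balls of radius $K^{-1/2}$, with $\kappa_i$ independent of $K$.

Distances are infima of lengths of paths in $X_{reg}$. So a compact subset of the regular part of a ball in the limit lies in the corresponding ball of the approximating metric for small $\tau$. Also, the metrics change by a bounded factor over times of order $1/K$. Hence, after decreasing $\kappa_i$ by a factor independent of $K$, the volume bound holds on $[T_\tau,T_\tau']$ for small $\tau$.

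Lemma \ref{improve} now gives $|\dot\omega|\leq C_iK^{7/8}<K$ on $[T_\tau,T_\tau']$. So $T_\tau=T$ for small $\tau$ in the sequence, and the limit is the required solution.
\end{proof}

\noindent{\bf Proof of Theorem A.1} \ Let $\varphi^i$ be the solution of Proposition \ref{exist}, with $2/i<t_0/16$. For $t\geq2/i$ it solves the K\"ahler-Ricci flow, and $\gamma=0$. There the differential inequalities in the proof of Lemma \ref{basic} hold with constants independent of $i$. Apply the maximum principle to
$$(t-t_0/16)\log\tr_\omega\theta-A\varphi\qquad\text{and then to}\qquad(t-t_0/8)\zeta^2|\partial u|^2+Au^2.$$
This gives $\tr_\omega\theta+|\nabla\dot\varphi|\leq C$ on $[t_0/4,T]$.

The quantity
$$\Lambda=\sup_{t\in[t_0/2,T]}(t-t_0/2)\sup_{X_{reg}}|\dot\omega_t|$$
is finite. Suppose $\Lambda\geq8(1+T)$. Choose $t$ such that $K=\sup|\dot\omega_t|$ satisfies $(t-t_0/2)K\geq\Lambda/2$. Then $|\dot\omega|\leq4K$ on $[t-2/K,t]$. Lemma \ref{lip}, Lemma \ref{noncol} with $t_1=t_0/4$, and Lemma \ref{improve} all apply with constants independent of $i$. They give $K\leq CK^{7/8}$. Hence $\Lambda\leq C$, and
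\begin{equation}\label{equiv}
e^{-C|t-t'|}\omega_{t'}\leq\omega_t\leq e^{C|t-t'|}\omega_{t'}\qquad\text{for }t,t'\in[t_0,T],
\end{equation}
with $C$ independent of $i$.

The time derivatives of $\varphi^i$ and $\hat\varphi$ are uniformly bounded, so $\|\varphi^i-\hat\varphi\|_{L^\infty}\to0$ at time $1/i$. On $[1/i,T]$ they solve the same equation. Let $\varphi$ be either of them. By concavity, $(1-\beta)\varphi+c\beta(\varphi_0^i+\psi)-C\beta t$ is a subsolution which tends to $-\infty$ at $X_{sing}$. Comparing it with the other solution and letting $\beta\to0$, we find that $\varphi^i\to\hat\varphi$ uniformly. So (\ref{equiv}) passes to the given flow as an inequality of currents. Differentiating it in $t$ on $X_{reg}$ and using (\ref{krf}) proves the theorem. \qed

\medskip
\noindent{\bf Proof of Corollaries A.2 and A.3} \ By Theorem A.1 each $\omega(t)$ is admissible. The first two statements of Corollary A.2 follow from Theorem \ref{rcd}, the remarks after it, and (\ref{equiv}). The scalar curvature is $-S$, and $\Box_0S=-|\Ric|^2$ is bounded, so the third statement follows from Lemma \ref{lip}.

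After a divisorial contraction or a flip, the new variety has log terminal singularities, and the class of the continued flow is ample until the next singular time \cite[Sections 5.3 and 5.4]{ST}. By \cite[Section 3.3]{ST}, its potential and the time derivative of its potential are bounded on compact subintervals. So it is a weak K\"ahler-Ricci flow in the sense of Definition \ref{weak}, and Corollary A.3 follows. \qed

\end{document}
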